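\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Sg}{\mathbf{S}}
\newcommand{\Un}{\mathbf{U}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathscr{S}}
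\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\vp}{\varpi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Sat}{Sat}

\title[The spherical fundamental lemma for Siegel varieties]{The spherical fundamental lemma and smooth transfer for Siegel Friedberg--Jacquet varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endoscopic fundamental lemma for the symmetric variety $\GL_n(E)\backslash\U_{2n}$ for every spherical function and over every non-archimedean local field. This extends a theorem of Hameister and Leslie, which concerns the unit function and requires a large residue characteristic. In characteristic zero we also prove that smooth transfers exist. We first show that transfer on the tangent space commutes with the Fourier transform. We deduce that transfer on the variety commutes with a $p$-adic Berezin transform, whose coefficients generate all spherical functions from the unit.
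\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E/F$ be an unramified quadratic extension of non-archimedean local fields. This paper concerns endoscopy for the Siegel Friedberg--Jacquet variety $X^\Sg_n=\GL_n(E)\backslash\U_{2n}$. Hameister and Leslie \cite[Theorem 1.1]{HL} recently proved the fundamental lemma for the unit function on its tangent space, for $F$ of characteristic $p>n$. They carry this over to $p$-adic fields with $p$ sufficiently large, and for those fields they sketch a descent which gives the lemma for the unit function on $X_n^\Sg$ itself.

We prove the fundamental lemma on $X_n^\Sg$ for all spherical functions, and in particular for the whole spherical Hecke algebra of $\U_{2n}$. There is no condition on $F$; dyadic fields and fields of characteristic $2$ are allowed. For $F$ of characteristic zero we also prove the existence of smooth transfer, with $E/F$ possibly ramified.

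\subsection{Background and motivation}

Leslie, Xiao and Zhang \cite{LXZ} relate the periods of automorphic forms on $\U_{2n}$ over the Siegel Levi subgroup to central $L$-values by means of a relative trace formula. That formula is unstable. According to \cite{LXZ,HL}, its unstable terms should be compared with stable terms on the endoscopic varieties
\[
X^\fe=X_r^\Sg\times X_s^\Un\quad(r+s=n),\qquad X_s^\Un=(\U_s\times\U_s)\backslash\U_{2s}.
\]
Such a comparison needs three local statements at the finite places. The fundamental lemma for the unit is used at almost all places, smooth transfer at the remaining ones, and the fundamental lemma for the Hecke algebra serves to separate the terms of the spectral expansion.

The first statement is the subject of \cite{HL}, where it is proved with a relative Hitchin fibration. Earlier, the case $r=0$ of the fundamental lemma was proved in characteristic zero in \cite{LXZ}, which also conjectures smooth transfer in that case and obtains partial results. The unit fundamental lemma for the endoscopy of $X_n^\Un$ is due to Leslie \cite{Les22,Les25}. Our proofs do not use these relative fundamental lemmas.

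\subsection{Main theorems}\label{ss:main}

Let $\cO,\vp,v,q$ be the ring of integers, a uniformizer, the valuation and the residue cardinality of $F$. We extend $v$ and $|\cdot|=q^{-v}$ to $E$. Let $\eta$ be the quadratic character of $E/F$ and $\Herm_n$ the space of Hermitian matrices. The tangent spaces of the two varieties are
\[
V_n^\Sg=\Herm_n\times\Herm_n,\qquad V_n^\Un=\{(w,w^*): w\in M_n(E)\}.
\]
The group $H=\GL_n(E)$ acts on the first by $h(x,y)=(hxh^*,h^{*-1}yh^{-1})$, and $H=\U_n\times\U_n$ acts on the second by $w\mapsto h_1wh_2^*$.

We realize the $F$-points of the varieties as idempotents, which gives good integral models also when $q$ is even. Thus $X_n^\Sg$ is the set of idempotents $e\in M_{2n}(E)$ whose image and kernel are Lagrangian for the skew-Hermitian form $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and $X_n^\Un$ is the set of idempotents of rank $n$ which are self-adjoint for $\diag(1_n,-1_n)$. In each case the unitary group $G$ of the form acts by conjugation, and $H$ is the stabilizer of $e_0=\diag(1_n,0)$. Put $K=G(\cO)$. On any of these spaces, $\one$ denotes the characteristic function of the integral points.

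A point $\xi$ determines two $n\times n$ matrices $a$ and $c$. For $\xi=(x,y)\in V$ they are $a=xy$ and $c=y$. For $\xi=e\in X$ they are the upper left and lower left blocks. Let $P_\xi\in F[t]$ be the characteristic polynomial of $a$. We call $\xi$ and $P_\xi$ \emph{regular} if $P_\xi$ is separable and $P_\xi(0)\ne0$; on $X$ we also require $P_\xi(1)\neq0$.

Fix $n=r+s$ and put $V^\fe=V_r^\Sg\times V_s^\Un$. Let $P_1,P_2$ be monic of degrees $r,s$, with $P=P_1P_2$ regular. If $\xi$ is a point of $V_n^\Sg$ or $X_n^\Sg$ above $P$, then $cP_1(a)$ is a Hermitian matrix of rank $s$. Let $\kappa(\xi)$ be the value of $\eta$ on the determinant of its non-degenerate part. A function $f$ on $V_n^\Sg$ or $X_n^\Sg$ \emph{matches} a function $f'$ on $V^\fe$ or $X^\fe$ if, for all such $P_1,P_2$,
\begin{equation}\label{eq:match}
\sum_{\xi}\kappa(\xi)\Orb(f,\xi)=|\Res(P_1,P_2)|^{-1}\sum_{(\xi_1,\xi_2)}\Orb(f',(\xi_1,\xi_2)).
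\end{equation}
Here $\Res$ is the resultant, and the sums run over the rational orbits above $P$ and above $(P_1,P_2)$. The groups $H(\cO)$ have volume one. The stabilizers on the two sides are the same torus and are given the same measure.

\begin{thm}\label{thm:unit}
Over every non-archimedean local field $F$, the unit function on $V_n^\Sg$ matches the unit function on $V^\fe$.
\end{thm}

This is the identity of \cite[Theorem 1.1]{HL} without its hypothesis on $F$; see Remark \ref{rem:norm}.

For the variety we need a spherical transform. By \emph{hyperbolic coordinates} we mean the given coordinates in the Siegel case, and in the unitary case a fixed basis of $\cO_E^{2n}$ in which the form is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $\beta(e)\in\Herm_n$ be the lower left block of $e$ in these coordinates. Write $\Delta_j$ for the leading principal minors, with $\Delta_0=1$, and put
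\begin{equation}\label{eq:theta}
\Theta_z=\prod_{j=1}^n\big((-1)^{j-1}q^{n-j+\frac12}z_j\big)^{v(\Delta_j)-v(\Delta_{j-1})},\qquad
Z(\phi,z)=\int_X\phi(e)\,\Theta_z(\beta(e))\,de,
\end{equation}
where $de$ is the measure of a $G$-invariant volume form. For $\phi\in\Cc(X)^K$ define
\[
\sS\phi(z)=Z(\phi,z)/Z(\one,z).
\]
Let $\cR_n$ be the ring of Laurent polynomials in $z_1,\dots,z_n$ invariant under permutations and inversions of the variables. The Satake transform $\Sat$ identifies the spherical Hecke algebra $\mathcal H(G)$ with $\cR_n$.

\begin{thm}\label{thm:main}
Let $F$ be any non-archimedean local field.
\begin{enumerate}
\item For $X=X_n^\Sg$ or $X_n^\Un$, the map $\sS$ is an isomorphism $\Cc(X)^K\to\cR_n$. For $h\in\mathcal H(G)$ one has $\sS(h*\phi)(z)=\Sat(h)(z_1^2,\dots,z_n^2)\,\sS\phi(z)$.
\item Every $\phi\in\Cc(X_n^\Sg)^K$ matches the spherical function $\phi^\fe$ on $X^\fe$ defined by
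\[
(\sS\otimes\sS)\phi^\fe(z',z'')=\sS\phi\big((-1)^sz',\,(-1)^{r+1}z''\big).
\]
\end{enumerate}
\end{thm}

For $X_n^\Un$ over a $p$-adic field with $p$ odd, part (1) is due to Hironaka and Komori \cite{HK}. The signs in part (2) disappear on squaring, so we obtain the fundamental lemma in its customary form.

\begin{cor}
Let $h\mapsto h^\fe$ be the homomorphism $\mathcal H(\U_{2n})\to\mathcal H(\U_{2r}\times\U_{2s})$ given by the inclusion $\cR_n\subset\cR_r\otimes\cR_s$. Then $h*\one$ matches $h^\fe*\one$ for every $h$.
\end{cor}

The functions $h*\one$ form a submodule of rank one in a free module of rank $2^n$, and Theorem \ref{thm:main} covers the whole module.

\begin{ex}
Let $n=1$, and let $\phi_1$ be the characteristic function of the set of $e$ whose entries have least valuation $-1$. One computes $\sS\phi_1=q^{1/2}(z+z^{-1})-2$ on $X_1^\Sg$ and $\sS\phi_1=q^{1/2}(z+z^{-1})$ on $X_1^\Un$. So for $(r,s)=(0,1)$, the function $\phi_1$ matches $-\phi_1-2\cdot\one$.
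\end{ex}

The unitary spaces have pure inner forms indexed by pairs $(W_1,W_2)$ of Hermitian spaces. A function matches a family of functions on these forms if \eqref{eq:match} holds with the right side summed over the forms.

\begin{thm}\label{thm:transfer}
Let $F$ have characteristic zero and let $E/F$ be any quadratic field extension. Every function in $\Cc(V_n^\Sg)$ matches a family of test functions on the pure inner forms of $V^\fe$. The same holds for $X_n^\Sg$ and $X^\fe$.
\end{thm}

We do not prove smooth transfer in positive characteristic or over archimedean fields.

\subsection{The Fourier and Berezin transforms}

The main input is Waldspurger's theorem \cite{Wal97} that endoscopic transfer for unitary Lie algebras commutes with the Fourier transform. Through the contraction maps of \cite{Les19,LXZ}, orbital integrals on $V^\Sg$ and $V^\Un$ become orbital integrals on such Lie algebras. We show that the Fourier transform on $V$ then becomes two Lie algebra Fourier transforms separated by matrix inversion. The sign that inversion produces in $\kappa$ agrees with a Weil index on $V_s^\Un$, and this accounts for the unitary factor of $V^\fe$. The outcome is that transfer from $V_n^\Sg$ to $V^\fe$ commutes with the Fourier transform (Theorem \ref{thm:fourier}). Theorem \ref{thm:unit} follows by the Weil representation argument of Beuzart-Plessis \cite{BP21}. That Fourier compatibility can imply a fundamental lemma was observed by Kazhdan and Varshavsky \cite{KV}. Theorem \ref{thm:transfer} follows by the strategy of W.~Zhang \cite{Zha}.

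The variety $X$ is open in a compact flag variety. The standard intertwining operator of a degenerate principal series on that flag variety yields a $G$-equivariant operator $\cB_T$ on $X$, a $p$-adic analogue of the Berezin transform of real symmetric spaces (see \cite{Ner}). In one chart $\cB_T$ is built from the Fourier transform on $V$ and multiplication by invariant functions, so it commutes with transfer. In a second chart we find that it acts on spherical transforms by a product of gamma factors. Its Laurent coefficients therefore generate all spherical functions from $\one$. Mao and Wan \cite{MW} use gamma factors in a similar way for the Jacquet--Ye comparison on Hermitian matrices.

Finally, we reach positive characteristic by the method of close local fields of Deligne and Kazhdan; see \cite{BI} for its use with other fundamental lemmas.

\subsection{Structure of the article}

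Section \ref{s:inv} sets up orbital integrals and descent. Section \ref{s:fourier} treats the Fourier transform and Section \ref{s:unit} the unit element. Section \ref{s:berezin} constructs the Berezin transform and computes its eigenvalues. Section \ref{s:proof} proves Theorems \ref{thm:unit} and \ref{thm:main}, and Appendix \ref{s:app} proves Theorem \ref{thm:transfer}. Throughout, $C$ and $\delta$ denote positive constants which may change from line to line.

\section{Invariant theory and orbital integrals}\label{s:inv}

In this section $E/F$ is any separable quadratic field extension.

\subsection{Orbits and measures}

For Hermitian spaces $W_1,W_2$ of dimension $n$, put $V^\Un=\mathrm{Hom}(W_2,W_1)$, and define $X^\Un$ using $W_1\oplus W_2$ with the form on $W_2$ negated. In the Siegel case $W_1,W_2$ denote the two standard Lagrangians. We regard $(x,y)\in V$ as the endomorphism $\left(\begin{smallmatrix}0&x\\y&0\end{smallmatrix}\right)$ of $W_1\oplus W_2$.

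We also use the space $\Herm(W)$ of self-adjoint operators on a Hermitian space $W$, with $H=\U(W)$. There $a=\xi$, the matrix $c$ is the form of $W$, and regular means separable. The \emph{unramified setting} is the one in which $E/F$ is unramified and all Hermitian spaces are standard.

In every case the stabilizer of a regular point above $P$ is the norm one torus $J_P$ of $E[t]/P$. The orbits above $P$, taken over all pure inner forms, correspond to the isomorphism classes of Hermitian spaces equipped with a self-adjoint operator of characteristic polynomial $P$. Normalize $\Res(P_1,P_2)=\prod(\alpha_2-\alpha_1)$, where $\alpha_i$ runs over the roots of $P_i$. Then
\begin{equation}\label{eq:kappa}
\kappa(\xi)=\eta(\Res(P_1,P_2))\,\eta\big(\det c|_{\ker P_2(a)}\big).
\end{equation}

Fix $\iota\in E^\times$ of trace zero, a unit if $E/F$ is unramified. We give $J_P$ the Haar measure for which the $\cO$-span of $\iota,\iota t,\dots,\iota t^{n-1}$ in its Lie algebra has volume $|\Disc P|^{1/2}$. This depends only on the algebra $F[t]/P$ and is compatible with products. Put
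\[
I(f)(P)=|\Disc P|^{1/2}\sum_\xi\Orb(f,\xi),\qquad
I^\kappa(f)(P_1,P_2)=|\Disc P|^{1/2}\sum_\xi\kappa(\xi)\Orb(f,\xi),
\]
and define $I$ on a product of spaces factor by factor. Then \eqref{eq:match} says that $I^\kappa(f)=I(f')$. Both sides are locally constant on the regular set.

On $\Herm(W)$, $V^\Sg$ and $V^\Un$ we have the Weyl integration formula
\begin{equation}\label{eq:weyl}
\int f(\xi)\,u(P_\xi)\,d\xi=\mathsf v\int I(f)(P)\,u(P)\,dP ,
\end{equation}
where $dP$ is Haar measure on the coefficients and $\mathsf v>0$ is a constant. Indeed, over a separable closure $H$ and its representation split, and the Jacobian of the orbit map at a point with $a=\diag(\alpha_i)$ is $\pm\prod_{i\ne j}(\alpha_i-\alpha_j)$. In the unramified setting, with integral points of volume one, $\mathsf v=\#H(\cO/\vp)\,q^{-\dim H}$. So $\mathsf v I(f)$ is the density of the pushforward of $f\,d\xi$. A coprime factorization persists under small changes of $P$, so $\mathsf vI^\kappa(f)$ is locally the density of the pushforward of $\kappa f\,d\xi$.

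\begin{remark}\label{rem:norm}
In \cite{HL} the sign is normalized to be $1$ on a Kostant--Rallis section, and the exponent $r_\fe$ there is $v(\Res(P_1,P_2))$. On a section where $y$ is unimodular, $(\cO_E^n,a,y)$ is $\cO_E[t]/P$ with a unit multiple of the form $\tr\big(\bar fg/\tfrac{dP}{dt}\big)$. Then $yP_1(a)$ induces the analogous unimodular form on $\cO_E[t]/P_2$, so $\kappa=1$. Exchanging $x$ and $y$ multiplies $\kappa$ by $\eta(P_2(0))$, and the right side of \eqref{eq:match} vanishes when this sign is $-1$. So the choice of section does not matter. On $X$, for odd $q$, the same reasoning compares $\kappa\,|\Res|$ with the transfer factor of \cite[Appendix A]{HL}, whose coordinate is $2a-1$.
\end{remark}

\subsection{The Cayley chart}

For $(x,y)\in V$ with $\det(1-xy)\ne0$, let
\begin{equation}\label{eq:cayley}
e(x,y)=\begin{pmatrix}1\\y\end{pmatrix}(1-xy)^{-1}\begin{pmatrix}1&-x\end{pmatrix}.
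\end{equation}
Its image is the graph of $y$ and its kernel is the graph of $x$. This identifies $\{P_\xi(1)\ne0\}\subset V$ equivariantly with the dense open set $\{\det a\neq0\}\subset X$, which contains the regular points. For $\phi$ on $X_n^\Sg$ and $\phi'$ on $X^\fe$, define functions on $V_n^\Sg$ and $V^\fe$ by
\[
\phi^\natural=|P(1)|^{-n}\,\phi\circ e,\qquad
\phi'^\natural=\theta\,|P_1(1)|^{-r}|P_2(1)|^{-s}\,\phi'\circ e,\qquad
\theta=\eta(P_1(1))^s\,\eta(P_2(1))^{r+1}.
\]
Here the polynomials are those of the point of $V$.

\begin{lem}\label{lem:chart}
The functions $\phi$ and $\phi'$ match if and only if $\phi^\natural$ and $\phi'^\natural$ satisfy \eqref{eq:match} wherever $P(1)\neq0$.
\end{lem}

\begin{proof}
The chart replaces each root $\alpha$ by $(1-\alpha)^{-1}$, and it replaces $y$ by $y(1-xy)^{-1}$. Hence it multiplies $\Res(P_1,P_2)$ by $P_1(1)^{-s}P_2(1)^{-r}$, and the determinant in \eqref{eq:kappa} by $P_2(1)^{-1}$.
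\end{proof}

The involution $e\mapsto1-e$ of $X$ sends $(a,c)$ to $(1-a,-c)$. It therefore preserves matching up to the constant $\eta(-1)^{rs+s}$, which is $1$ in the unramified setting.

\subsection{Descent}

Let $U$ be any one of our spaces. For a set $\omega$ of polynomials, write $U_\omega$ for the set of points above $\omega$.

\begin{lem}\label{lem:descent}
Let $P=P'P''$ with $P',P''$ monic and coprime. Every $\xi\in U$ above $P$ is canonically a direct sum $\xi'\oplus\xi''$ of points above $P'$ and $P''$ in spaces $U',U''$ of the same type. Moreover:
\begin{enumerate}
\item If $P_i=P_i'P_i''$ are the induced factorizations, then
\[
\kappa(\xi)=\eta\big(\Res(P_1',P_2'')\Res(P_1'',P_2')\big)\,\kappa(\xi')\,\kappa(\xi'').
\]
\item In the unramified setting, if $P',P''$ are integral and coprime modulo $\vp$, then $I(\one)$ and $I^\kappa(\one)$ are the products of the corresponding quantities for $P'$ and $P''$.
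\item For small compact open neighborhoods $\omega',\omega''$ of $P',P''$, multiplication is a homeomorphism of $\omega'\times\omega''$ onto a neighborhood $\omega$ of $P$, and
\[
U_\omega=\bigsqcup H\times^{H'\times H''}(U'_{\omega'}\times U''_{\omega''}).
\]
The union is over the pairs of pure inner forms $U',U''$ with sum $U$. In particular, test functions on $U_\omega$ and on $\bigsqcup U'_{\omega'}\times U''_{\omega''}$ give the same systems of orbital integrals.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf a$ be $\xi$ on $\Herm(W)$, $\xi^2$ on $V$, and $1-(e-e_0)^2$ on $X$. It is self-adjoint. On $V$ and $X$ it commutes with $\xi$ and $e_0$, and it has characteristic polynomial $P$ on both $W_1$ and $W_2$. For $X$ this last fact, and the fact that the summands of $e$ have the correct ranks, follow by continuity from the chart \eqref{eq:cayley}, where $\mathsf a=\diag(1-xy,1-yx)^{-1}$. The orthogonal decomposition $\ker P'(\mathsf a)\oplus\ker P''(\mathsf a)$ splits $\xi$ and varies continuously with $\xi$. This gives (3), and (1) follows from \eqref{eq:kappa}.

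The integral $\Orb(\one,\xi)$ counts the $J_P$-orbits of self-dual lattices stable under $\xi$ (and under $e_0$, for $V$ and $X$), each weighted by the inverse volume of its stabilizer. In (2) the two projectors lie in $\cO[\mathsf a]$, so every such lattice splits. The resultants in (1) are units, and (2) follows.
\end{proof}

\section{Transfer and the Fourier transform}\label{s:fourier}

In this section $F$ has characteristic zero and $E/F$ is any quadratic field extension. Fix a nontrivial additive character $\psi$ of $F$. A non-degenerate quadratic space $(U,Q)$ has the unitary Fourier transform
\[
\cF f(\xi)=\int f(\xi')\,\psi\big(Q(\xi+\xi')-Q(\xi)-Q(\xi')\big)\,d\xi'
\]
and a Weil index $\gamma$, characterized by $\cF(\psi\circ Q)=\gamma\cdot\psi\circ(-Q)$ \cite{Wei}. We take $Q=\frac12\tr a^2$ on $\Herm(W)$ and $Q=\tr xy$ on $V$. Let $\gamma_0$ be the index of the norm form of $E$, so that $\gamma_0^2=\eta(-1)$. For $\dim W=m$ and $\dim W_i=s$, put
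\[
\gamma(W)=\gamma_0^{\binom m2}\eta(\det W)^{m-1},\qquad
\gamma(W_1,W_2)=\gamma_0^{s^2}\eta(\det W_1\det W_2)^s .
\]
Diagonalizing the forms shows that $\gamma(W_1,W_2)$ is the index of $V^\Un$, and that $\gamma(W)$ is the index of $\Herm(W)$ divided by that of its subspace of diagonal matrices.

\begin{thm}\label{thm:fourier}
If $f\in\Cc(V_n^\Sg)$ matches a family $(f_{W_1,W_2})$ of test functions on the forms of $V^\fe$, then $\cF f$ matches $\big(\gamma(W_1,W_2)\,\cF f_{W_1,W_2}\big)$.
\end{thm}

The statement is unaffected by rescaling the Haar measures on the groups $H$. In this section we rescale them so that $\mathsf v=1$ in \eqref{eq:weyl} for the self-dual measures.

\subsection{Waldspurger's theorem}

On $\Herm(W)$, the function $\kappa\,|\Res|$ is, up to a constant, the Langlands--Shelstad transfer factor for the endoscopic group $\U_r\times\U_s$; see \cite[\S2]{Les19}. Let $\cI$ be the space of functions $I(g)$, where $g$ is a test function on $\Herm(W')\times\Herm(W'')$ and $W',W''$ are quasi-split of dimensions $r,s$.

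\begin{thm}[Waldspurger]\label{thm:wald}
There is a linear operator $\Phi$ on $\cI$ with the following properties. Let $W,W',W''$ be any Hermitian spaces of dimensions $n,r,s$, and let $f\in\Cc(\Herm(W))$ and $g\in\Cc(\Herm(W')\times\Herm(W''))$. Then $I^\kappa(f)$ and $I(g)$ lie in $\cI$, and
\[
\Phi I^\kappa(f)=\gamma(W)\,I^\kappa(\cF f),\qquad \Phi I(g)=\gamma(W')\gamma(W'')\,I(\cF g).
\]
\end{thm}

This is the existence of endoscopic transfer and its compatibility with the Fourier transform, applied to $\U(W)$ and to the inner form $\U(W')\times\U(W'')$. It holds over every $p$-adic field, by \cite{Wal97} together with the fundamental lemma in large residue characteristic \cite{LN,Ngo}. See \cite[Theorem 4.1.3]{KV}.

\subsection{A tempered estimate}

We shall need to sum infinite series of matching functions. Let $U$ be a product of spaces of the types $\Herm(W)$, $V^\Sg$, $V^\Un$. The action of $H$ extends to a linear action of $\mathsf L=H(E)$. For the three types, $\mathsf L$ is $\GL(W)$, the group $\GL_n(E)^2$ acting on $x$ and $y$ separately, and $\GL(W_1)\times\GL(W_2)$. Fix a lattice $U_0\subset U$. Let $\omega$ be a compact set of invariants each of whose component polynomials is separable with nonzero constant term.

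\begin{lem}\label{lem:estimate}
Let $K'\subset\mathsf L$ be a compact open subgroup. There is $C$ such that, for all $N\ge1$ and all $K'$-invariant $g\in\Cc(U)$ supported in $\vp^{-N}U_0$,
\[
\int_{U_\omega}|g|\le CN^C\|g\|_2 .
\]
\end{lem}

\begin{proof}
Let $H_N$ be the set of $h\in H$ such that the entries of $h^{\pm1}$ have valuation at least $-N$. We claim that there is a compact set $\Sigma\subset U$ with $U_\omega\cap\vp^{-N}U_0\subset H_{CN}\Sigma$ for all $N\geq1$.

It suffices to treat one factor. By a finite subdivision of $\omega$, we may identify all the algebras $F[t]/P$ with one \'etale algebra $A$, so that $t$ stays in a compact set of generators. Take first $\Herm(W)$ or $V^\Sg$, and fix a lattice $\Lambda_0$ in the space on which $a$ acts. Then $a$ and $c^{\pm1}$ have size $q^{O(N)}$. The lattice generated by $\Lambda_0$ over the maximal order of $A\otimes E$ is at distance $O(N)$ from $\Lambda_0$, and is free of rank one. In terms of a generator, the form is $\tr(b\,\bar uu')$, where $b\in A^\times$ and $b^{\pm1}$ has size $q^{O(N)}$. Rescaling the generator by an element of $A^\times$, we bring $b$ into a fixed compact set. We obtain a lattice $\Lambda$ at distance $O(N)$ from $\Lambda_0$, relative to which $a$ and $c^{\pm1}$ are bounded.

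For $V^\Sg$, write $\Lambda=h\Lambda_0$; then $h^{-1}\xi$ is bounded. For $\Herm(W)$, such lattices fall into finitely many $\U(W)$-orbits, and we conclude in the same way. For $V^\Un$, apply this to $ww^*$, so that after moving $w$ by $\U(W_1)$ we have $ww^*$ in a compact set of invertible operators. On isomorphisms, the map $w\mapsto ww^*$ is open and its fibers are $\U(W_2)$-orbits. So $w=w_0h_2$ with $w_0$ in a compact set of isomorphisms, and $h_2$ has size $q^{O(N)}$. This proves the claim.

Enlarge $\Sigma$ so that it is open and $K'$-stable. By the claim,
\[
\int_{U_\omega}|g|\le C\int_{H_{CN}}\langle|g|,h\one_\Sigma\rangle\,dh .
\]
The unitary representation $L^2(U)$ of $\mathsf L$ is tempered. For Hermitian matrices this follows from the Plancherel formula of \cite{BP22}, and for $V^\Un$ from that of $\GL_n(E)$. By \cite{CHH}, the integrand is therefore at most $C\|g\|_2\,\Xi_{\mathsf L}(h)$, where $\Xi$ is Harish-Chandra's function. On a maximal split torus of $H$, the modulus characters of parabolic subgroups of $\mathsf L=H(E)$ are the squares of those of $H$. Hence $\Xi_{\mathsf L}\le CN^C\,\Xi_H^2$ on $H_N$, and $\int_{H_N}\Xi_H^2\le CN^C$, by \cite[\S II.1]{Wal03}.
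\end{proof}

\begin{definition}
A series $\sum_{k\ge k_0}g_k$ of test functions on $U$ is \emph{controlled} if one open subgroup of $\mathsf L$ fixes all its terms and, for $k\geq1$, the function $g_k$ is supported in $\vp^{-Ck}U_0$, is invariant under translation by $\vp^{Ck}U_0$, and satisfies $\|g_k\|_2\le Cq^{-\delta k}$.
\end{definition}

Full and partial Fourier transforms preserve controlled series. By Lemma \ref{lem:estimate} and \eqref{eq:weyl}, a controlled series satisfies
\begin{equation}\label{eq:sum}
I\Big(\sum g_k\Big)=\sum I(g_k),\qquad I^\kappa\Big(\sum g_k\Big)=\sum I^\kappa(g_k)
\end{equation}
in $L^1_{\mathrm{loc}}$ of the set where $P$ is separable and $P(0)\ne0$.

The basic example is $f=\sum_kf\cdot\one_{v(P(0))=k}$, for a test function $f$. Indeed, $P(0)$ is a relative invariant of $\mathsf L$, and the part of a compact set on which a given nonzero polynomial has valuation at least $k$ has volume $O(q^{-\delta k})$.

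\subsection{Proof of Theorem \ref{thm:fourier}}

Cutting by $v(P(0))$ preserves matching. By \eqref{eq:sum}, we may therefore assume that all the functions have compact support in $\{P(0)\ne0\}$.

Let $D_i$ be the product of the roots of $P_i$, and let $P_i^\vee$ be the monic polynomial with the inverse roots. Define operators $\mathsf R_k$ on functions of $(P_1,P_2)$ by
\[
(\mathsf R_kI)(P_1^\vee,P_2^\vee)=\sigma_1\sigma_2\,|D_1D_2|\,\one_{v(D_1D_2)=k}\;I(P_1,P_2),
\]
where
\[
\sigma_1=\eta(-1)^{\binom r2}\eta(D_1)^{r-1},\qquad \sigma_2=\eta(-1)^{\binom s2}\eta(D_2)^s .
\]
For $f'=f_{W_1,W_2}$ we shall prove the identities
\begin{equation}\label{eq:hankel}
I^\kappa(\cF f)=\sum_k\Phi\mathsf R_k\Phi\,I^\kappa(f),\qquad
\gamma(W_1,W_2)\,I(\cF f')=\sum_k\Phi\mathsf R_k\Phi\,I(f')
\end{equation}
in $L^1_{\mathrm{loc}}$. They imply the theorem, since the left sides are locally constant.

\emph{The Siegel side.} Let $Y\subset\Herm_n$ be the set of invertible matrices. For $y\in Y$, let $W_y$ be the Hermitian space $(E^n,y)$. The map $x\mapsto a=xy$ identifies $\Herm_n$ with $\Herm(W_y)$, and the self-dual measure is $da=|\det y|^n\,dx$. Thus $dx\,dy=da\cdot|\det y|^{-n}dy$. Put
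\[
\varphi(y',y)=\int f(x,y)\,\psi(\tr xy')\,dx\in\Cc(\Herm_n\times Y).
\]
For fixed $y$, the function $a'\mapsto|\det y|^n\varphi(ya',y)$ is the Fourier transform on $\Herm(W_y)$ of $a\mapsto f(ay^{-1},y)$.

For a function $\Psi(y',y)$, let $I'(\Psi)$ be the density of the pushforward of $\kappa\Psi\,|\det y|^{-n}dy'dy$, where the polynomial and $\kappa$ are those of the pair $(a,c)=(y^{-1}y',y)$. Define $I''(\Psi)$ in the same way with $y$ and $y'$ exchanged. Let $\cF_y$ be the Fourier transform in $y$. Apply Theorem \ref{thm:wald} for each fixed $y$, respectively each fixed $y'$, and integrate; the integrals are finite sums. We get
\begin{equation}\label{eq:twosteps}
\Phi I^\kappa(f)=I'\big(\gamma(W_y)\varphi\big),\qquad
I^\kappa(\cF_y\Psi)=\Phi I''\big(\gamma(W_{y'})^{-1}\Psi\big)\quad\text{for }\Psi\in\Cc(Y\times Y).
\end{equation}

We compare $I''$ at $(P_1^\vee,P_2^\vee)$ with $I'$ at $(P_1,P_2)$. The two measures differ by the factor $|D_1D_2|^{-n}$, and $dP^\vee=|D_1D_2|^{-n-1}dP$. Together these contribute $|D_1D_2|$. By \eqref{eq:kappa}, the two signs $\kappa$ differ by $\eta(-1)^{rs}\eta(D_1)^s\eta(D_2)^{r+1}$. Finally,
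\[
\gamma(W_y)^{-1}\gamma(W_{y'})^{-1}=\eta(-1)^{\binom n2}\eta(D_1D_2)^{n-1}.
\]
The product of the last two factors is $\sigma_1\sigma_2$. So for $\varphi_k=\varphi\cdot\one_{v(\det y^{-1}y')=k}$, the relations \eqref{eq:twosteps} give
\[
I^\kappa(\cF_y\varphi_k)=\Phi\mathsf R_k\Phi\,I^\kappa(f).
\]
The series $\cF f=\sum_k\cF_y\varphi_k$ is controlled, and the first identity of \eqref{eq:hankel} follows.

\emph{The endoscopic side.} Let $\pi\colon V_s^\Un\to\Herm(W_1)$ be the map $w\mapsto ww^*$. Pushforward by $\pi$ preserves $I$. It takes test functions supported on isomorphisms to test functions, because $\pi$ is a submersion there. For $g\in\Cc(V_s^\Un)$,
\[
\cF(\pi_*g)(a)=\int g(w)\,\psi(\tr w^*aw)\,dw .
\]
For invertible $a$, the form $\tr w^*aw$ has index $\gamma(W_1,W_2)\eta(\det a)^s$, and the map $w\mapsto aw$ has modulus $|\det a|^{2s}$. Weil's formula for the Fourier transform of a quadratic character therefore gives
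\[
\cF(\pi_*\cF g)(-a)=\gamma(W_1,W_2)\,\eta(\det(-a))^s\,|\det a|^{-s}\,\cF(\pi_*g)(a^{-1}).
\]
Since $\gamma(W_1,W_2)^2=\eta(-1)^{s}$, this can be written as
\begin{equation}\label{eq:weil}
\gamma(W_1,W_2)\,\pi_*\cF g=\cF\,\mathsf J\,\cF\,\pi_*g,\qquad
(\mathsf J\varphi)(a)=\eta(\det a)^s|\det a|^{-s}\varphi(a^{-1}).
\end{equation}
The operator $\mathsf J$ is unitary on $L^2(\Herm(W_1))$. The Jacobian computed above shows that
\[
\gamma(W_1)^{-1}I(\mathsf J\varphi)(P_2^\vee)=\sigma_2\,|D_2|\;\gamma(W_1)\,I(\varphi)(P_2).
\]

Now let $\varphi$ be the Fourier transform of $\pi_*f'$ in the variable $x$ of $V_r^\Sg$ and in the variable $a\in\Herm(W_1)$. Let $\varphi_k$ be its part where $v(\det y^{-1}y')+v(\det a)=k$, and let $g_k$ be the Fourier transform of $\mathsf J\varphi_k$ in $y$ and $a$. On the support of $\varphi_k$ the operator $a$ is bounded and $a^{-1}$ has size $q^{O(k)}$. It follows that $\sum g_k$ is a controlled series on $V_r^\Sg\times\Herm(W_1)$. By \eqref{eq:weil}, its sum is $\gamma(W_1,W_2)\,\pi_*\cF f'$.

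Apply the second formula of Theorem \ref{thm:wald} twice, as in \eqref{eq:twosteps}. Between the two applications, the Siegel factor contributes $\sigma_1|D_1|$, by the case $s=0$ of the computation on the Siegel side. The unitary factor contributes $\sigma_2|D_2|$. Thus $I(g_k)=\Phi\mathsf R_k\Phi\,I(f')$, which proves the second identity of \eqref{eq:hankel}. \qed

\section{The unit element}\label{s:unit}

From now until the appendix we are in the unramified setting, and $\psi$ has conductor $\cO$. The constants $\gamma(W)$ and $\gamma(W_1,W_2)$ equal $1$, and $\cF\one=\one$. In this section $F$ is a $p$-adic field. The following lemma is the argument of \cite{BP21}.

\begin{lem}\label{lem:uncertainty}
Let $U,U'$ be non-degenerate quadratic spaces and let $A$ be a vector space. On $\Cc(A\times U)\oplus\Cc(A\times U')$, let $m_b$ be multiplication by $\psi(bQ)$, and let $\cF$ be the Fourier transform along $U$ and $U'$. Let $\cN$ be a subspace stable under $\cF$ and all $m_b$. If $\cF\mathbf f=\mathbf f$, and $m_b\mathbf f-\mathbf f\in\cN$ for all $b\in\vp^{-1}\cO$, then $m_b\mathbf f-\mathbf f\in\cN$ for all $b\in F$.
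\end{lem}

\begin{proof}
The operator $\tau=m_\vp\cF m_{1/\vp}\cF^{-1}m_\vp\cF^{-1}$ preserves $\cN$ and fixes $\mathbf f$ modulo $\cN$. On each summand it is a multiple of the action of $\pm\diag(\vp,\vp^{-1})$ in the Weil representation. Hence $\tau^{-1}m_b\tau=m_{\vp^{-2}b}$, and we iterate.
\end{proof}

\begin{prop}\label{prop:unit}
The unit functions match for each of the pairs $(\Herm_n,\Herm_r\times\Herm_s)$, $(V_n^\Sg,V^\fe)$ and $(X_n^\Sg,X^\fe)$.
\end{prop}

The first case is the classical fundamental lemma for unitary Lie algebras. We include a proof so that small $p$ is visibly covered.

\begin{proof}
We use induction on $n$, for all $F$ at once. Let $\cN$ be the space of matching pairs, let $\mathbf f=(\one,\one)$, and put $D=I^\kappa(\one)-I(\one)$. Then $D$ vanishes unless $P$ is integral. By Lemma \ref{lem:descent}(2) and induction, it also vanishes unless the reduction of $P$ is a power of an irreducible polynomial $\pi$.

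\emph{The space $\Herm_n$.} We may assume $rs\ne0$. Suppose first that $d=\deg\pi>1$. Let $F_d/F$ be the unramified extension of degree $d$. By Hensel's lemma, $\cO[t]/P=\cO_{F_d}[t]/P^\flat$ with $\deg P^\flat=n/d$, and likewise for $P_1,P_2$. We have $|\Res(P_1,P_2)|_F=|\Res(P_1^\flat,P_2^\flat)|_{F_d}$. The trace from $F_d$ identifies the Hermitian spaces and the lattices being counted with those for $E\otimes F_d$ over $F_d$.

If $d$ is odd, this identification preserves $\kappa$, and $D=0$ by induction. If $d$ is even, then $E\otimes F_d$ splits, there is a single orbit, and $\kappa=1$. In that case $D=0$ is the parabolic descent formula for the unit function of $\mathfrak{gl}_{n/d}(F_d)$.

Thus $D$ is supported where $P\equiv(t-\alpha)^n \pmod\vp$ for some $\alpha\in\cO$. Suppose $p\mid n$. Then $\tr a\in\vp\cO$ on this set, so $(\psi(\vp^{-1}\tr a)-1)\mathbf f\in\cN$. Applying $\cF$ and Theorem \ref{thm:wald}, we find that $D$ is invariant under translating all roots by $\vp^{-1}$. Since $D$ is supported on integral polynomials, $D=0$.

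Suppose $p\nmid n$. Then both spaces and their lattices split into the scalars $A$ and the part of trace zero. The Fourier transform along $A$ preserves $\cN$, because translation by scalars does. Hence so does the Fourier transform along the part of trace zero. In terms of the elementary symmetric functions $\mathsf e_i$ of the roots of $P$, the quadratic form on that part is
\[
Q=\tfrac{n-1}{2n}\,\mathsf e_1^2-\mathsf e_2 .
\]
It has integral coefficients, and it lies in $\vp\cO$ when $P\equiv(t-\alpha)^n$. Lemma \ref{lem:uncertainty} gives $(\psi(bQ)-1)D=0$ for all $b\in F$. So $D$ vanishes on the dense set $Q\ne0$, and hence everywhere.

\emph{The space $V$.} If $\pi\ne t$, then $\det xy$ is a unit. A stable lattice $\Lambda_1\oplus\Lambda_2$ then has $\Lambda_2=y\Lambda_1$. For both $V^\Sg$ and $V^\Un$ we are therefore counting self-dual lattices stable under $a$, and $D=0$ by the previous case. So $D$ is supported where $P\equiv t^n$, and there $Q=\tr xy\in\vp\cO$. Theorem \ref{thm:fourier} and Lemma \ref{lem:uncertainty} give $D=0$ as before.

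\emph{The variety $X$.} Replacing $e$ by $1-e$ if necessary, we may assume that $\det a$ is a unit. Then $e(x,y)$ is integral if and only if $x$ and $y$ are, and $\det(1-xy)$ is a unit. Lemma \ref{lem:chart} reduces the claim to the case of $V$.
\end{proof}

\section{Spherical functions and the Berezin transform}\label{s:berezin}

Let $X$ be $X_n^\Sg$ or $X_n^\Un$. In \S\ref{ss:cartan} the field $F$ is arbitrary. In the rest of this section it has characteristic zero.

\subsection{The Cartan decomposition}\label{ss:cartan}

Let $L_+$ and $L_-$ be the image and kernel of $e$. In hyperbolic coordinates, the points with $\det\beta(e)\ne0$ are
\begin{equation}\label{eq:hyp}
e=\begin{pmatrix}x\\1\end{pmatrix}u^{-1}\begin{pmatrix}1&-x'\end{pmatrix},\qquad u=x-x'\in Y .
\end{equation}
Here $x,x'$ are Hermitian in the Siegel case, and $x'=-x^*$ in the unitary case. We call this the \emph{hyperbolic chart}. On it, $\beta(e)=u^{-1}$ and $de=|\det u|^{-2n}d\xi$, where $d\xi$ is the Haar measure on the space of pairs $(x,x')$.

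\begin{lem}\label{lem:cartan}
The $K$-orbits $X_\lambda$ on $X$ are indexed by the partitions $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$. The nonzero elementary divisors of $e\in X_\lambda$ are the $\vp^{-\lambda_i}$.
\end{lem}

\begin{proof}
Modulo $\vp$, the space is an orthogonal sum of hyperbolic planes, each of which meets the reductions of $L_+$ and $L_-$ in lines. Each plane has $q+1\ge3$ isotropic lines, so some Lagrangian is transverse to both reductions. By Witt's theorem and the smoothness of $G$, we may move $e$ by $K$ to a point \eqref{eq:hyp} with $x,x'$ integral. The integral unipotent elements of the Siegel parabolic act transitively on such points with given $u$. The Levi factor $\GL_n(\cO_E)$ brings $u$ to the form $\diag(\vp^{\lambda_i})$ \cite{Jac}. The elementary divisors can be read off from \eqref{eq:hyp}.
\end{proof}

Let $\one_\lambda$ be the characteristic function of $X_\lambda$, and let
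\[
\cC=\{z\in(\C^\times)^n: |z_j|<q^{-1}|z_{j+1}|\ (j<n),\ |z_n|<q^{-1/2}\}.
\]
For $z\in\cC$, the function $\Theta_z$, extended by zero, is continuous on $\Herm_n$. So $Z(\phi,z)$ converges there. On $X_\lambda$ we have $v(\Delta_j(\beta))\ge-(\lambda_1+\dots+\lambda_j)$, with equality for all $j$ near $u=\diag(\vp^{\lambda_i})$. Hence
\begin{equation}\label{eq:triangular}
\sS\one_\lambda\in z^{-\lambda}\cdot\C[[z_1/z_2,\dots,z_{n-1}/z_n,z_n]]^\times .
\end{equation}

Let $\mathsf B\subset G$ be the Borel subgroup stabilizing the standard flag in the first Lagrangian, with modulus character $\delta_{\mathsf B}$. The function $\Theta_z\circ\beta$ transforms under $\mathsf B$ by the character $\delta_{\mathsf B}^{1/2}(t)\prod_jz_j^{-2v(t_j)}$ of the torus $(E^\times)^n$. So $g\mapsto Z(g\phi,z)$ is a spherical vector in an unramified principal series with Satake parameter $z^{2}$. This proves the formula for $\sS(h*\phi)$ in Theorem \ref{thm:main}(1).

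\subsection{Intertwining operators}

For $n$-dimensional subspaces $L,L'\subset E^{2n}$, let $[L,L']$ be the absolute value of the determinant formed from bases of $L\cap\cO_E^{2n}$ and $L'\cap\cO_E^{2n}$. For a matrix $x$, let $\mu_0(x)$ be the maximum of $1$ and the absolute values of its minors. We consider three vector spaces $\mathsf V$, each embedded by taking graphs in a homogeneous space $\overline{\mathsf V}$ of a compact group $\mathsf K$.
\begin{enumerate}
\item[(a)] $\mathsf V=\Herm_n$ in the Lagrangian Grassmannian, with $\mathsf K=K$, $\mathsf N=\det$, $\rho=[\,,]$ and $\mu=\mu_0$.
\item[(b)] The product of two copies of (a), with the functions $\mathsf N,\rho,\mu$ multiplied.
\item[(c)] $\mathsf V=M_n(E)$ in the Grassmannian, with $\mathsf K=\GL_{2n}(\cO_E)$, $\mathsf N(w)=\det ww^*$, $\rho=[\,,]^2$ and $\mu=\mu_0^2$.
\end{enumerate}
A \emph{chart} is any $\mathsf K$-translate of this embedding. In a chart,
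\[
\rho(\xi,\xi')=\frac{|\mathsf N(\xi-\xi')|}{\mu(\xi)\mu(\xi')},
\]
and the $\mathsf K$-invariant measure is $dp=\mu^{-2n}d\xi$.

Put $T=q^{-\sigma}$, $\epsilon=(-1)^{n-1}$ and $\mathsf m_T=(\epsilon T)^{v(\mathsf N)}$. The local functional equation for $\mathsf N$ states that there is a nonzero rational function $\mathsf c(T)$ such that
\begin{equation}\label{eq:fe}
\int|\mathsf N|^{-\sigma-n}g=\mathsf c(T)\int\mathsf m_T\,\cF g\qquad(g\in\Cc(\mathsf V))
\end{equation}
as rational functions of $T$. See \cite[\S3]{KS} or \cite{Hir} for Hermitian matrices, and \cite[Theorem 3.3]{GJ} for $M_n(E)$.

\begin{lem}\label{lem:intertwine}
There are operators $M_T$ on the locally constant functions on $\overline{\mathsf V}$ with the following properties.
\begin{enumerate}
\item For each $\Psi$, the map $T\mapsto M_T\Psi$ takes values in a finite-dimensional space, is rational, and has no pole in $0<|T|\le1$.
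\item For $|T|\ge q^n$, the operator $\mathsf c(T)M_T$ has kernel $\rho^{-\sigma-n}$.
\item In every chart,
\[
\mu^{-\sigma-n}M_T\Psi=\cF^{-1}\big(\mathsf m_T\,\cF(\mu^{\sigma-n}\Psi)\big).
\]
This holds for $0<|T|\le1$ if $\Psi$ has compact support in the chart, and it holds in $L^2$ for all $\Psi$ if $|T|=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $M_T$ by (2). It commutes with $\mathsf K$, so it preserves the finite-dimensional space of functions fixed by any principal congruence subgroup. A function in that space is determined by finitely many of its values in a given chart. If $\Psi$ has compact support in the chart, then \eqref{eq:fe} shows that those values are rational in $T$ and given by (3). The integral in (3) converges absolutely for $0<|T|\le1$. Every $\Psi$ is a finite sum of functions with compact support in charts, so (1) follows.

Let $|T|=1$. Then $\mu^{\sigma-n}\Psi\in L^2(\mathsf V)$ for every $\Psi$. The operator $M_T$ is symmetric for the bilinear pairing given by $dp$, and $\cF^{-1}\mathsf m_T\cF$ is symmetric for the one given by $d\xi$. Pairing with functions of compact support in the chart gives (3) for all $\Psi$.
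\end{proof}

Take $\Psi=\mu^{n-\sigma}g$ in case (a). The Laurent expansion of $M_T\Psi$ at $T=0$ has finitely many negative terms, and $\mu^{-\sigma}=T^i$ where $\mu=q^i$. Comparing coefficients in (3), we find that for each $g\in\Cc(\Herm_n)$ there is $C$ with
\begin{equation}\label{eq:support}
\operatorname{supp}\cF^{-1}\big(\one_{v(\det)=k}\,\cF g\big)\subset\{\mu_0\le Cq^k\}\qquad\text{for all }k .
\end{equation}

\subsection{The Berezin transform}

Embed $X_n^\Sg$ in the space $\overline{\mathsf V}$ of (b) by $e\mapsto(L_+,L_-)$, and $X_n^\Un$ in that of (c) by $e\mapsto L_+$. The images are open. Both \eqref{eq:cayley} and \eqref{eq:hyp} come from charts. Put $\nu(e)=[L_+,L_-]$, so that $\nu=q^{-|\lambda|}$ on $X_\lambda$. We have $de=\nu^{-2n}dp$, and
\begin{equation}\label{eq:numu}
\nu\mu=|P(1)|\ \text{ in the Cayley chart},\qquad \nu\mu=|\det u|\ \text{ in the hyperbolic chart}.
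\end{equation}

\begin{definition}
The \emph{Berezin transform} of $\phi\in\Cc(X)$ and its coefficients $b_k\phi$ are defined by
\[
\cB_T\phi=\nu^{\sigma+n}M_T(\nu^{\sigma-n}\phi)=\sum_kT^k\,b_k\phi\qquad(0<|T|\le1).
\]
\end{definition}

\begin{lem}\label{lem:bk}
The operators $b_k$ preserve $\Cc(X)$ and commute with $G$. For fixed $\phi$, the functions $b_k\phi$ are uniformly bounded and are supported in $\{\nu\ge q^{-k-C}\}$.
\end{lem}

\begin{proof}
Write $M_T(\nu^{\sigma-n}\phi)=\sum_{j\ge j_0}T^j\Psi_j$. The $\Psi_j$ are uniformly bounded by Lemma \ref{lem:intertwine}(1). On the compact open set $\nu=q^{-i}$ we have $b_k\phi=q^{-ni}\Psi_{k-i}$. This gives the bounds and the compact support.

For $|T|\ge q^n$, the kernel of $\mathsf c(T)\cB_T$ with respect to $de'$ is
\[
\left(\frac{[L_+,L_+']\,[L_-,L_-']}{[L_+,L_-]\,[L_+',L_-']}\right)^{-\sigma-n}.
\]
In the unitary case we have used $[L^\perp,L'^\perp]=[L,L']$. This cross-ratio is $G$-invariant. By rationality, $\cB_T$ commutes with $G$ for all $T$, and so do its coefficients.
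\end{proof}

\subsection{Eigenvalues}

Put
\[
\Gamma(z)=\prod_{j=1}^n\frac{1-q^{-1/2}z_j^{-1}}{1-q^{-1/2}z_j},\qquad
\mathsf G(T,z)=\frac{\Gamma(zT)}{\Gamma(z/T)}=\sum_k\mathsf G_k(z)T^k ,
\]
the expansion being taken at $T=0$. A direct computation gives
\begin{equation}\label{eq:G}
\mathsf G(T,z)=q^{-n}T^{-2n}\exp\sum_{k\ge1}\frac{q^{-k/2}-q^{k/2}}k\,T^k\sum_{j=1}^n(z_j^k+z_j^{-k}).
\end{equation}
The power sums generate $\cR_n$, so the $\mathsf G_k$ generate $\cR_n$ as an algebra.

\begin{prop}\label{prop:eigen}
For $\phi\in\Cc(X)$ and $z\in\cC$, one has $Z(b_k\phi,z)=\mathsf G_k(z)\,Z(\phi,z)$.
\end{prop}

We need two lemmas. The first is standard. The second is a form of the functional equation of \cite{Hir}, which we prove in order to fix the signs.

\begin{lem}\label{lem:generic}
Consider $X$ with the action of $G$, or $Y$ with the action of $\GL_n(E)$, and let $\mathsf B$ be a Borel subgroup. For all unramified characters $\chi$ of $\mathsf B$ outside a proper closed subvariety, a $(\mathsf B,\chi)$-equivariant distribution which vanishes on the open $\mathsf B$-orbits is zero.
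\end{lem}

\begin{proof}
By \cite{HW} there are finitely many $\mathsf B$-orbits, and the involution attached to any point preserves some maximal split torus of $\mathsf B$. If it inverts that torus, then it sends $\mathsf B$ to an opposite Borel subgroup, and the orbit is open. So the stabilizer of a point in a non-open orbit contains a nontrivial split torus. The orbit carries a nonzero equivariant distribution only if $\chi$ has a prescribed restriction to this torus.
\end{proof}

Put $\Omega_z=\Theta_{\epsilon z}$ and $\Theta_z^\vee(u)=|\det u|^{-n}\Theta_z(u^{-1})$. Let $z^*=(z_n^{-1},\dots,z_1^{-1})$.

\begin{lem}\label{lem:gindikin}
For $g\in\Cc(Y)$,
\[
\int\Omega_z\,\cF g=\Gamma(z)\int\Theta_z^\vee\,g\quad(z\in\cC),\qquad
\int\Theta_z^\vee\,\cF g=\Gamma(z)^{-1}\int\Omega_z\,g\quad(z^*\in\cC).
\]
\end{lem}

\begin{proof}
Reversing the order of the basis exchanges $\Theta_z^\vee$ and $\Omega_{z^*}$, and $\Gamma(z^*)=\Gamma(z)^{-1}$. So it suffices to prove the first formula. By Lemma \ref{lem:generic} and continuity in $z$, we may assume that all trailing principal minors are nonzero on the support of $g$.

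Write the two variables as $\left(\begin{smallmatrix}b&w^*\\w&u\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}b'&w'^*\\w'&u'\end{smallmatrix}\right)$, with $b,b'\in F$. With $z'=(z_2,\dots,z_n)$ we have
\begin{align*}
\Omega_z&=\big((-q)^{n-1}q^{1/2}z_1\big)^{v(b)}\,\Omega_{z'}(u-ww^*/b),\\
\Theta_z^\vee&=\big(q^{1/2}z_1^{-1}\big)^{v(b'-w'^*u'^{-1}w')}(-q)^{v(\det u')}\,\Theta^\vee_{z'}(u').
\end{align*}
We take the Fourier transform of the first expression one variable at a time. By induction, the transform in $u$ replaces the last factor by $\Gamma(z')\Theta_{z'}^\vee(u')\,\psi(w^*u'w/b)$. By Weil's formula, the transform in $w$ replaces $\psi(w^*u'w/b)$ by $(-q)^{v(\det(u'/b))}\psi(-bw'^*u'^{-1}w')$. The transform in $b$ is then Tate's integral
\[
\int(q^{1/2}z_1)^{v(b)}\psi(bb'')\,db=\frac{1-q^{-1/2}z_1^{-1}}{1-q^{-1/2}z_1}\,(q^{1/2}z_1^{-1})^{v(b'')},\qquad b''=b'-w'^*u'^{-1}w' .
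\]
The result is $\Gamma(z)\Theta^\vee_z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eigen}]
By Lemma \ref{lem:bk}, the two sides are $\mathsf B$-equivariant distributions in $\phi$ with the same character. By Lemma \ref{lem:generic} and continuity in $z$, we may assume that $\phi$ has compact support in the hyperbolic chart. Fix $z$ and take $|T|$ small. By Lemma \ref{lem:bk}, the integral $Z(\cB_T\phi,z)$ converges absolutely and equals $\sum_kT^kZ(b_k\phi,z)$.

Put $f=|\det u|^{\sigma-n}\phi$ and $\tilde f=\cF^{-1}(\mathsf m_T\cF f)$. By Lemma \ref{lem:intertwine} and \eqref{eq:numu}, we have $\cB_T\phi=|\det u|^{\sigma+n}\tilde f$, and $\tilde f$ is integrable. Let $g\in\Cc(Y)$ and $\tilde g\in L^1(\Herm_n)$ be the pushforwards of $f$ and $\tilde f$ under the linear map $u$. Then
\[
Z(\phi,z)=\int g\,\Theta^\vee_{zT},\qquad Z(\cB_T\phi,z)=\int\tilde g\,\Theta^\vee_{z/T}.
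\]
The Fourier transform of a pushforward under $u$ is the restriction of the Fourier transform to a copy of $\Herm_n$. On that copy $\mathsf N=\pm\det^2$, in both the Siegel and the unitary case. Hence $\cF\tilde g=T^{2v(\det)}\cF g$, that is,
\[
\tilde g=\sum_kT^{2k}g_k,\qquad g_k=\cF^{-1}\big(\one_{v(\det)=k}\,\cF g\big).
\]
The $g_k$ are uniformly bounded. By \eqref{eq:support}, the support of $g_k$ has volume $O(q^{Ck})$, and on it $|\Theta^\vee_{z/T}|=O(q^{Ck}|T|^{-k})$, with $C$ depending only on $z$ and $n$. So for small $|T|$ we may integrate term by term. Both $zT$ and $(z/T)^*$ lie in $\cC$, and Lemma \ref{lem:gindikin} gives
\[
\int\tilde g\,\Theta^\vee_{z/T}
=\frac1{\Gamma(z/T)}\int T^{2v(\det)}\,\Omega_{z/T}\,\cF g
=\frac1{\Gamma(z/T)}\int\Omega_{zT}\,\cF g
=\frac{\Gamma(zT)}{\Gamma(z/T)}\int g\,\Theta^\vee_{zT}.
\]
Now compare coefficients of $T^k$.
\end{proof}

Let $\cR_n^{\le m}\subset\cR_n$ be the span of the orbit sums of the monomials $z^\lambda$ with $|\lambda|\le m$.

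\begin{cor}\label{cor:iso}
For every $m$, the map $\sS$ is an isomorphism from the span of $\{\one_\lambda:|\lambda|\le m\}$ onto $\cR_n^{\le m}$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:eigen} and \eqref{eq:G}, every $R\in\cR_n^{\le m}$ equals $\sS\phi$ for some $\phi\in\Cc(X)^K$. Among the $\lambda$ occurring in $\phi$, choose one with $|\lambda|$ maximal and, subject to this, lexicographically maximal. By \eqref{eq:triangular}, the monomial $z^{-\lambda}$ occurs in $\sS\phi$. So $|\lambda|\le m$. Thus the image of the span contains $\cR_n^{\le m}$, and the two spaces have the same dimension.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Characteristic zero}

On $X^\fe$ define
\[
\cB_T^\fe=\cB_{(-1)^sT}\otimes\cB_{(-1)^{r+1}T}=\sum_kT^k\,b_k^\fe .
\]

\begin{prop}\label{prop:commute}
If $\phi\in\Cc(X_n^\Sg)$ matches $\phi'\in\Cc(X^\fe)$, then $b_k\phi$ matches $b_k^\fe\phi'$ for every $k$.
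\end{prop}

\begin{proof}
We work in the Cayley chart, where $\mathsf N=\pm P(0)$. For $|T|=1$, Lemma \ref{lem:intertwine}(3) and \eqref{eq:numu} give
\begin{equation}\label{eq:Bchart}
(\cB_T\phi)^\natural=T^{v(P(1))}\;\cF^{-1}\,(\epsilon T)^{v(P(0))}\,\cF\big(T^{v(P(1))}\phi^\natural\big)
\end{equation}
in $L^2(V_n^\Sg)$. Exactly the same formula, with $P=P_1P_2$ and $\epsilon=(-1)^{n-1}$, holds for $(\cB^\fe_T\phi')^\natural$. Indeed, the two sign changes of $T$ produce the factor $\theta$ in each of the outer multipliers. In the middle multiplier, the Siegel factor carries the sign $(-1)^{r-1}(-1)^s=\epsilon$, and the sign on the unitary factor is immaterial because $v(P_2(0))$ is even.

Put $f_l=\phi^\natural\cdot\one_{v(P(1))=-l}$. By \eqref{eq:numu},
\[
f_l=\sum_j q^{-nl}\,\one_{\mu=q^{l+j}}\cdot\big(\phi\,\one_{\nu=q^{-j}}\big),
\]
where $j$ runs over a finite set independent of $l$. The functions $\phi\one_{\nu=q^{-j}}$ are locally constant on the compact space $\overline{\mathsf V}$. Hence they, like $\mu$, are fixed by an open subgroup of $\mathsf L$ and by a lattice of translations. Moreover $\|f_l\|_2^2$ is the integral of $|\phi|^2$ over the part of $X$ where $v(\det a)=l$, so it is $O(q^{-\delta l})$. Thus $\sum f_l$ is controlled. The same holds for the series $\sum f_l'$ formed from $\phi'$.

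Take the coefficient of $T^k$ in \eqref{eq:Bchart}. On the set $v(P(1))=i$ we obtain
\[
(b_k\phi)^\natural=\sum_l\epsilon^{k-i+l}\,\cF^{-1}\big(\one_{v(P(0))=k-i+l}\;\cF f_l\big),
\]
and the same formula for $(b_k^\fe\phi')^\natural$ in terms of the $f_l'$. These two series are again controlled. By Lemma \ref{lem:chart}, $f_l$ matches $f_l'$. By Theorem \ref{thm:fourier}, the two series therefore match term by term. By \eqref{eq:sum}, the identity \eqref{eq:match} holds for their sums almost everywhere on $v(P(1))=i$, and hence at all regular points there by local constancy. Lemma \ref{lem:chart} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:unit} and \ref{thm:main} in characteristic zero]
Theorem \ref{thm:unit} is contained in Proposition \ref{prop:unit}. Theorem \ref{thm:main}(1) follows from Corollary \ref{cor:iso} and \S\ref{ss:cartan}.

For part (2), consider the space of transforms $\sS\phi$ such that $\phi$ matches $\phi^\fe$. It contains $1$ by Proposition \ref{prop:unit}. By \eqref{eq:G}, the function $\mathsf G(T,z)$ is a product over the variables $z_j$, and $\mathsf G(-T,z)=\mathsf G(T,-z)$. Proposition \ref{prop:eigen} therefore gives $(b_k\phi)^\fe=b_k^\fe\phi^\fe$. By Proposition \ref{prop:commute}, our space is stable under multiplication by every $\mathsf G_k$. So it is all of $\cR_n$.
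\end{proof}

\subsection{Transfer to positive characteristic}

Let $F$ have characteristic $p$. For every $N$ there is a $p$-adic field $F^\sharp$ and an isomorphism $\cO/\vp^N\cong\cO^\sharp/(\vp^\sharp)^N$ respecting the uniformizers. It suffices to take the same residue field and ramification index at least $N$. The isomorphism extends to the unramified quadratic extensions, compatibly with conjugation. We show that each quantity in the theorems has the same value for $F$ and $F^\sharp$ once $N$ is large.

\emph{Spherical transforms.} Up to a constant depending only on $q$ and the monomial, a coefficient of $Z(\one_\lambda,z)$ is the volume of a set
\[
\{e\in X_\lambda: v(\Delta_j(\beta(e)))=k_j\text{ for all }j\}.
\]
By \eqref{eq:numu}, this set is bounded in the hyperbolic chart, with a bound independent of the field. It is defined by prescribing the least valuations of finitely many families of minors. So its volume is a point count modulo $\vp^N$ for large $N$.

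Each coefficient of the series \eqref{eq:triangular} is therefore the same for $F$ and $F^\sharp$ when $N$ is large. For every $F^\sharp$, that series lies in the finite-dimensional space $\cR_n^{\le|\lambda|}$. Hence it does so for $F$, and the two transforms $\sS\one_\lambda$ are equal for large $N$. Corollary \ref{cor:iso} and Theorem \ref{thm:main}(1) follow for $F$. It also follows that, for large $N$, the function $(\one_\lambda)^\fe$ has the same expansion in the basis $\one_{\lambda'}\otimes\one_{\lambda''}$ over both fields.

\emph{Orbital integrals.} By Lemma \ref{lem:chart}, it remains to compare $I^\kappa(f)(P_1,P_2)$, and the stable integrals of the same kind, for $f=\one$ or $f=\one_\lambda\circ e$ on a space $V$. In the second case $P(1)\ne0$. Above polynomials with the same value of $|P(1)|$, the support of $f$ is then bounded independently of the field, by \eqref{eq:numu}. After rescaling by a fixed power of $\vp$, we may work in $V(\cO)$. Let $\chi\colon V(\cO)\to\cO^n$ be the map $\xi\mapsto P_\xi$.

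Hermitian matrices can be diagonalized by $\GL_n(\cO_E)$. So on $\chi^{-1}(P)$ we have $\kappa=(-1)^j$, where $j$ is the least valuation of an $s\times s$ minor of $yP_1(xy)$. The fiber $\chi^{-1}(P)$ is compact, and $\chi$ is a submersion along it. We may therefore choose $m$ with the following three properties on the set $\{\chi\equiv P\bmod\vp^m\}$:
\begin{itemize}
\item $j<m$;
\item some maximal minor of $d\chi$ has valuation less than $m$;
\item the valuations of minors which define $f$ are determined by $\xi$ modulo $\vp^m$.
\end{itemize}
Let $g$ be $(-1)^jf$ on this set and $0$ elsewhere.

By Hensel's lemma, $\chi$ maps Haar measure on each ball $\xi+\vp^mV(\cO)$ in this set to a multiple of Haar measure on $\chi(\xi)+\vp^md\chi_\xi(V(\cO))$. This is a coset of a lattice containing $\vp^{2m}\cO^n$. The density of the pushforward of $g\,d\xi$ is thus constant on $P+\vp^{2m}\cO^n$, and at $P$ it equals
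\[
q^{2m(n-\dim V)}\sum_{\substack{\xi\in V(\cO/\vp^{2m})\\ \chi(\xi)\equiv P}}g(\xi).
\]
Take $N\ge2m$ large, and lift $P_1,P_2$ modulo $\vp^N$ to $F^\sharp$. The lifts are regular, the three properties persist, and the sum is unchanged. The constant $\mathsf v$ in \eqref{eq:weyl} depends only on the residue field. So $I^\kappa(f)(P_1,P_2)$ has the same value for both fields. The stable integrals are treated in the same way, without the sign.

Each instance of Theorem \ref{thm:unit} or Theorem \ref{thm:main}(2) over $F$ is therefore equivalent to an instance over some $F^\sharp$. This completes the proofs. \qed

\appendix

\section{Smooth transfer}\label{s:app}

We prove Theorem \ref{thm:transfer} by induction on $n$. Here $F$ has characteristic zero and $E/F$ is arbitrary. Call a function \emph{transferable} if it matches some family. Multiplying both sides by a locally constant function of $P$ preserves matching. By a partition of unity, we may therefore work above a small neighborhood $\omega$ of an arbitrary monic polynomial $P_0$.

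\subsection{Descent to lower rank}\label{ss:lower}

Suppose that $P_0=P'P''$, with coprime factors of positive degree. This case is the same for $V$ and $X$. By Lemma \ref{lem:descent}(3), a function $f$ supported above $\omega$ has the orbital integrals of a finite sum of products $f'\otimes f''$, and we may assume there is one term.

If $P_1P_2\in\omega$, then $P_i=P_i'P_i''$ uniquely, with $P_1'P_2'\in\omega'$ and $P_1''P_2''\in\omega''$. Partition the compact set of such pairs $(P_1,P_2)$ into finitely many small boxes in the variables $P_1',P_2',P_1'',P_2''$. By Lemma \ref{lem:descent}(1), on each box $I^\kappa(f)$ is a constant times
\[
I^\kappa(f')(P_1',P_2')\;I^\kappa(f'')(P_1'',P_2'').
\]
By induction both factors are sums of stable orbital integrals. Now apply Lemma \ref{lem:descent}(3) in the opposite direction, to the Siegel factor and to the unitary factor. This produces a family of test functions supported above the box with these stable integrals. Summing over the boxes shows that $f$ is transferable.

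\subsection{The tangent space}

Let $f\in\Cc(V_n^\Sg)$ be supported where $P(0)\ne0$. Integrating over $y$ as in the proof of Theorem \ref{thm:fourier}, and applying Theorem \ref{thm:wald}, we get $I^\kappa(f)=I(g)$ for some $g$ on $\Herm(W')\times\Herm(W'')$. We may take $g$ supported on invertible operators.

Such a $g$ has the stable integrals of a family of test functions on the forms of $V^\fe$. For the first factor, $\GL_r(E)\times^{\U(W')}\Herm(W')$ is open in $V_r^\Sg$. For the second, take $W_1=W''$. As $W_2$ varies, the maps $w\mapsto ww^*$ on isomorphisms are submersions whose images cover the invertible operators. So $f$ is transferable. Together with \S\ref{ss:lower}, this shows that every test function vanishing on the nilpotent cone $\{P=t^n\}$ is transferable.

Let $\ell$ be a linear form on $\Cc(V_n^\Sg)$ which vanishes on all transferable functions. It is supported on the nilpotent cone. It is $H$-invariant, since $hf-f$ matches $0$. By Theorem \ref{thm:fourier}, its Fourier transform has the same two properties.

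We now use a criterion of Aizenbud and Gourevitch \cite[Proposition 7.3.7]{AG}, valid for symmetric pairs over local fields of characteristic zero. For a nilpotent $\xi\in V$, let $\mathbf h\in\operatorname{Lie}H$ be the neutral element of a graded $\mathfrak{sl}_2$-triple through $\xi$. Suppose that $V$ has no nonzero $H$-fixed vector, and that
\[
\tr\big(\operatorname{ad}\mathbf h\mid\operatorname{Lie}H_\xi\big)<\dim V
\]
for all nilpotent $\xi$. Then an invariant distribution vanishes if both it and its Fourier transform are supported on the nilpotent cone.

The inequality can be checked over $\overline F$. There our pair becomes $(\GL_{2n},\GL_n\times\GL_n)$, for which it was proved by Jacquet and Rallis \cite[Lemma 3.1]{JR}; see also \cite[\S7]{AG}. Hence $\ell=0$, and every test function on $V_n^\Sg$ is transferable.

\subsection{The variety}

If $P_0(0)\ne0$, then Lemma \ref{lem:chart} reduces the problem to the tangent space. If $P_0(1)\ne0$, we first apply $e\mapsto1-e$. If $P_0$ vanishes at both $0$ and $1$, then it has coprime factors of positive degree, and \S\ref{ss:lower} applies. This proves Theorem \ref{thm:transfer}. \qed

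\end{document}
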